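\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\lmo}{\operatorname{lmo}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ALG}{\textsf{ECFW}}
\newcommand{\Acvx}{\textsf{A}\textsubscript{\textsf{cvx}}}
\newcommand{\Acurv}{\textsf{A}\textsubscript{\textsf{curv}}}
\newcommand{\Aball}{\textsf{A}\textsubscript{\textsf{ball}}}

\title{Accelerated Frank--Wolfe on Arbitrary Convex Sets\\ via Hamiltonian Event Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

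\begin{document}
\maketitle

\begin{abstract}
\noindent We use Hamiltonian dynamics to accelerate the Frank--Wolfe method. For every smooth convex function on every compact convex set in $\R^d$, our randomized algorithm has last-iterate error $O(d\log k/k^2)$ after $k$ Frank--Wolfe steps. It stores $O(d)$ numbers and needs no strong convexity, polyhedral structure or curvature of the set. The algorithm takes the support function of the set as kinetic energy and discretizes the resulting flow by event-chain Monte Carlo, so that discretization errors do not accumulate. We also exhibit one quadratic problem on which every sequence of Frank--Wolfe steps, however chosen, has error $\Omega(d/k^2)$ infinitely often. This determines the best asymptotic rate of such methods in every dimension $d\ge3$, up to a factor $\log k$.
\end{abstract}

\section{Introduction}

Many constraint sets in machine learning and statistics are expensive to project onto, but easy to minimize a linear function over. This paper concerns the problem
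\[
    \min_{x\in K}\ f(x),
\]
where $f$ is smooth and convex and $K\subset\R^d$ is compact and convex. We can evaluate $f$ and $\nabla f$, and we access $K$ through a \emph{linear minimization oracle} $\lmo(g)\in\arg\min_{u\in K}\langle g,u\rangle$.

The basic algorithm for this problem is that of Frank and Wolfe \cite{FW56,LP66}. It is the forward Euler discretization of a flow:
\[
    \underbrace{\dot X_t=\lmo(\nabla f(X_t))-X_t}_{\text{Frank--Wolfe flow}}
    \ \xrightarrow{\text{forward Euler}}\
    \underbrace{x_k=(1-\gamma_k)x_{k-1}+\gamma_k\lmo(\nabla f(x_{k-1}))}_{\text{Frank--Wolfe method}} .
\]
Its error after $k$ steps is $O(C/k)$, where $C$ is the curvature constant of $f$ on $K$ \cite{Jaggi13}. With projections, Nesterov's method \cite{Nesterov83} reaches the rate $1/k^2$, and one would like the same improvement without them.

Two obstacles are known. First, the rate $1/k$ is optimal while $k\le d/2$ \cite{Jaggi13,Lan13}, so any improvement must depend on the dimension. Second, the method does not speed up by itself once $k$ exceeds $d$. Canon and Cullum \cite{CC68} showed that with exact line search it fails to reach $k^{-1-\epsilon}$ on fixed low-dimensional problems. The flow converges exponentially fast, so the loss comes from discretization, but Runge--Kutta schemes do not remove it \cite{CLS21}. Faster rates are known under additional structure, such as strong convexity of $K$ \cite{GH15}, or a strongly convex objective on a polytope \cite{LJ15}. Cutting-plane methods \cite{GLS88,LogLMO26} need no such structure and converge linearly, but their standard implementations maintain a $d\times d$ matrix or a comparable list of cuts. We are not aware of a published method with the $O(d)$ cost per oracle call of Frank--Wolfe that improves the exponent of $k$ on all convex sets.

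Our approach comes from a line of work that carries Hamiltonian Monte Carlo over to optimization. Fu and Wibisono \cite{FuW25} obtained accelerated rates from Hamiltonian flow with random integration times. Wang, Srinivasan, Fu, Mitra, Wilson and Wibisono \cite{WSF26} obtained them deterministically, by combining conservation of energy with averaging along the trajectory, and proposed Hamiltonian dynamics as a primitive for acceleration. Both works recover the rates of Nesterov's method. We show that the primitive also gives acceleration in the projection-free setting, where Nesterov's construction has not. Appendix~\ref{app:related} discusses further related work.

\subsection{Our contributions}

Our algorithm keeps a feasible point $x$ and an affine function $\ell\le f$, which is an average of tangent planes $\T_y$ of $f$. The duality gap $G(x,\ell)=f(x)-\min_K\ell$ bounds the error of $x$. Moving $x$ toward a minimizer of $\ell$, and moving $\ell$ toward $\T_x$, are the two halves of a Hamiltonian flow whose energy is a rescaled duality gap. The key observation (Lemma~\ref{lem:exchange}) is that the two moves change this energy at exactly opposite rates.

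This is the condition that underlies \emph{event-chain Monte Carlo} \cite{BKW09,PW12,MKK14}. We follow one move past the minimum of the energy until the energy has risen by an exponential random variable, and then switch to the other move. The result is ``Event-Chain Frank--Wolfe'' (\ALG), shown as Algorithm~\ref{alg}. With steps of size $\gamma\approx1/k$, a standard analysis pays $C\gamma^2$ in each of $1/\gamma$ steps and ends with error $C\gamma$. In the event chain, $C\gamma^2$ acts as a temperature. The gap is then bounded by the temperature times the dimension, up to a logarithm, which gives $dC\gamma^2$.

\begin{algorithm}[t]
\caption{Event-Chain Frank--Wolfe (\ALG)}\label{alg}
\begin{algorithmic}[1]
\State Draw $(x_0,\ell_0)$ according to \eqref{eq:init} and set $t=0$.
\For{$k=1,2,\dots$}
\State If $\min_K\T_{x_{k-1}}=f(x_{k-1})$, halt: $x_{k-1}$ is optimal.
\State Draw independent $\xi'_k,\xi_k\sim\mathrm{Exp}(1)$.
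\State \textbf{Dual move.} Let $\ell(s)=e^{-s}\ell_{k-1}+(1-e^{-s})\T_{x_{k-1}}$. Increase $s$ from $0$ until $e^{(t+s)/2}G(x_{k-1},\ell(s))/C$ exceeds its running minimum by $\xi'_k$. Set $\ell_k=\ell(s)$, $t\gets t+s$.
\State \textbf{Primal move.} Let $x(s)=e^{-s}x_{k-1}+(1-e^{-s})\lmo(\nabla\ell_k)$. Increase $s$ from $0$ until $e^{(t+s)/2}G(x(s),\ell_k)/C$ exceeds its running minimum by $\xi_k$. Set $x_k=x(s)$, $t\gets t+s$.
\EndFor
\end{algorithmic}
\end{algorithm}

We prove three results.
\begin{itemize}
\item \ALG{} has error $O(dC\log k/k^2)$, with high probability and simultaneously for all large $k$ (Theorem~\ref{thm:upper} and Corollary~\ref{cor:general}).
\item Its line searches can be carried out exactly with logarithmically many oracle calls in expectation. Accuracy $\varepsilon$ costs $\widetilde O(\sqrt{dC/\varepsilon})$ calls, with $O(d)$ memory and $O(d)$ arithmetic per call (Theorem~\ref{thm:calls}).
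\item On one fixed problem, no choice of step sizes and oracle queries achieves error below $dC/(1000k^2)$ for all large $k$ (Theorem~\ref{thm:lower}).
\end{itemize}
The table summarizes the rates for methods that take one Frank--Wolfe step per iteration. The two rows meet at $k\approx d$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c}
 & Upper bound & Lower bound\\ \hline
$k\le d/2$ & $C/k$ \ \cite{Jaggi13} & $C/k$ \ \cite{Jaggi13,Lan13}\\
$k\gg d$ & $dC\log k/k^2$ \ (Theorem~\ref{thm:upper}) & $dC/k^2$ infinitely often \ (Theorem~\ref{thm:lower})
\end{tabular}
\end{center}

\section{Preliminaries}

\paragraph{Notation.}
We write $f^\star=\min_Kf$, $a_+=\max(a,0)$, $a_-=\max(-a,0)$, and $B(o,r)$ for a closed Euclidean ball. The oracle $\lmo$ is a fixed Borel map. The tangent plane of $f$ at $x$ is $\T_x(y)=f(x)+\langle\nabla f(x),y-x\rangle$. For an affine function $\ell$ with slope $\nabla\ell$, we put $u(\ell)=\lmo(\nabla\ell)$, so that
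\[
    G(x,\ell)=f(x)-\ell(u(\ell)).
\]
If $\ell\le f$ on $K$, then $G(x,\ell)\ge f(x)-f^\star\ge0$ for $x\in K$. We work in exact real arithmetic.

\paragraph{Assumptions.}
The constants below are known to the algorithm.
\begin{description}
\item[\Acvx] (\textbf{Convexity}) $f$ is convex and continuously differentiable on $K$.
\item[\Acurv] (\textbf{Curvature $C>0$}) For all $x,u\in K$ and $\gamma\in[0,1]$,
\[
 f(x+\gamma(u-x))\le f(x)+\gamma\langle\nabla f(x),u-x\rangle+\tfrac C2\gamma^2 .
\]
\item[\Aball] (\textbf{Interior point}) $B(o,r)\subseteq K\subseteq B(o,R)$.
\end{description}
Assumption \Acurv{} is affine invariant. It holds with $C=LD^2$ if $f$ is $L$-smooth and $K$ has diameter $D$, measured in any norm. Assumption \Aball{} serves only to draw a random starting point, and Section~\ref{sec:general} removes it. It enters the bounds through the logarithm of
\[
    \chi=\frac Rr\Big(1+\frac\Gamma C\Big),\qquad\text{where }\ \Gamma=\max_K\T_o-\min_K\T_o .
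\]

\subsection{Hamiltonian dynamics with a linear minimization oracle}

Let $h_K(p)=\max_{u\in K}\langle p,u\rangle$ be the support function of $K$. We use it as the kinetic energy in the time-dependent Hamiltonian $H(S,p,A)=Af(S/A)+h_K(p)$, where $A$ is time. Hamilton's equations are
\[
    \frac{dS}{dA}=\lmo(-p),\qquad \frac{dp}{dA}=-\nabla f(S/A).
\]
The velocity is an oracle output, so the average velocity $x=S/A$ stays in $K$. Put $A=e^t$ and let $\ell$ be the running average of the tangent planes, so that $\nabla\ell=-p/A$. The equations become
\begin{equation}\label{eq:flow}
    \dot x=u(\ell)-x,\qquad \dot\ell=\T_x-\ell .
\end{equation}
Along this flow $e^tG(x,\ell)$ is conserved, a known property of best-response dynamics \cite{HS06,DO19}. We use \eqref{eq:flow} only as motivation. It cannot be simulated exactly, but each half of it can.

\begin{definition}
The \emph{primal flow} and the \emph{dual flow} are
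\[
 \phi^{\sP}_s(x,\ell)=\big(e^{-s}x+(1-e^{-s})u(\ell),\ \ell\big),\qquad
 \phi^{\sD}_s(x,\ell)=\big(x,\ e^{-s}\ell+(1-e^{-s})\T_x\big).
\]
\end{definition}

We identify $\ell$ with $(\nabla\ell,\ell(o))\in\R^{d+1}$. Each $\phi^i_s$ is a Borel bijection with inverse $\phi^i_{-s}$. By Fubini's theorem it multiplies Lebesgue measure by $e^{-n_is}$, where $n_\sP=d$ and $n_\sD=d+1$.

\paragraph{Initialization.}
Let $\zeta,\zeta'$ be uniform on $B(0,1)$ and let $\omega$ be uniform on $[-1,1]$, all independent. With $a=C/(C+\Gamma)$, set
\begin{equation}\label{eq:init}
 x_0=(1-a)\,u(\T_o)+a\,(o+r\zeta),\qquad
 \ell_0(y)=\T_o(y)-\frac C4+\frac C8\Big(\omega+\frac{\langle\zeta',y-o\rangle}R\Big).
\end{equation}
Thus $(x_0,\ell_0)$ is uniform on a set $\cZ_0$. The state space is the compact convex set $\cZ=K_0\times\cL$, where
\[
 K_0=\{x\in K:\T_o(x)\le\min_K\T_o+\tfrac32C\},\qquad
 \cL=\{\ell:0\le f-\ell\le C\text{ on }K\}.
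\]
The switching between the flows is governed by
\begin{equation}\label{eq:sigma}
 \sigma(x,\ell)=\T_x(u)-\tfrac12\big(f(x)+\ell(u)\big),\qquad u=u(\ell).
\end{equation}
The following elementary bounds are proved in Appendix~\ref{app:state}.

\begin{lemma}\label{lem:state}
Assume \emph{\Acvx}, \emph{\Acurv} and \emph{\Aball}. Then $\cZ_0\subseteq\cZ$, and both flows map $\cZ$ into itself for $s\ge0$. On $\cZ$ we have $0\le G\le3C$ and $|\sigma|\le2C$. Moreover, $\vol(\cZ)\le(6\chi)^{2d}\vol(\cZ_0)$.
\end{lemma}

\section{The event chain for minimizing convex $f$ over $K$}\label{sec:chain}

We assume \Acvx, \Acurv{} and \Aball{} until Section~\ref{sec:general}.

\subsection{Properties of the energy along the event chain}

For $z=(x,\ell)\in\cZ$, define the \emph{energy} and the two \emph{switching rates} by
\[
 E_t(z)=\frac{e^{t/2}}CG(z),\qquad
 \lambda_\sP(t,z)=\frac{e^{t/2}}C\sigma(z)_+,\qquad
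 \lambda_\sD(t,z)=\frac{e^{t/2}}C\sigma(z)_- .
\]
The exponent is $t/2$ because only one half of \eqref{eq:flow} runs at a time. For $i\in\{\sP,\sD\}$, we write $\bar i$ for the other mode.

\begin{lemma}\label{lem:exchange}
Let $z\in\cZ$ and $i\in\{\sP,\sD\}$. The function $s\mapsto E_{t+s}(\phi^i_sz)$ is convex and locally Lipschitz on $[0,\infty)$. The function $s\mapsto(\lambda_i-\lambda_{\bar i})(t+s,\phi^i_sz)$ is nondecreasing and is almost everywhere its derivative.
\end{lemma}

\begin{proof}
Put $\gamma=1-e^{-s}$ and $\psi(\gamma)=G(\phi^i_sz)$. The function $\psi$ is nonnegative, convex and Lipschitz on $[0,1)$. Write $\phi^i_sz=(x_\gamma,\ell_\gamma)$ and $u_\gamma=u(\ell_\gamma)$. A subgradient of $\psi$ is $\psi'(\gamma)=\langle\nabla f(x_\gamma),u_\gamma-x\rangle$ for $i=\sP$, and $\psi'(\gamma)=-(\T_x-\ell)(u_\gamma)$ for $i=\sD$. By \eqref{eq:sigma},
\[
 (1-\gamma)\psi'(\gamma)=
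 \begin{cases}
  \T_{x_\gamma}(u_\gamma)-f(x_\gamma)=\sigma-\frac12\psi(\gamma), & i=\sP,\\[2pt]
  \ell_\gamma(u_\gamma)-\T_x(u_\gamma)=-\sigma-\frac12\psi(\gamma), & i=\sD,
 \end{cases}
\]
where $\sigma$ is evaluated at $\phi^i_sz$. Hence $F(s)=e^{s/2}\psi(\gamma)$ has almost everywhere the derivative
\[
 q(s)=\tfrac12F(s)+e^{-s/2}\psi'(\gamma)=\pm e^{s/2}\sigma ,
\]
with the sign $+$ for $\sP$ and $-$ for $\sD$. Stieltjes integration by parts gives $dq=\frac14F\,ds+e^{-s/2}\,d\psi'$. Since $F\ge0$ and $\psi'$ is nondecreasing, $q$ is nondecreasing. Multiplying by $e^{t/2}/C$ proves the lemma.
\end{proof}

By Lemma~\ref{lem:exchange}, the rise of the energy above its running minimum during a move in mode $i$ is the integral of $\lambda_i$. So \ALG{} is a piecewise deterministic Markov process $(Z_t,I_t)$ in the sense of \cite{Davis84}. It starts in mode $\sD$, follows $\phi^i$ while in mode $i$, and leaves mode $i$ at rate $\lambda_i$. The rates are at most $2e^{t/2}$, so there are finitely many switches in bounded time.

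A move ends in finite time whenever $G$ has a positive limit along it, because the energy then tends to infinity. For a primal move the limit is $f(u)-\ell(u)$. This is almost surely positive, since $\ell$ keeps a positive weight on $\ell_0<f$. For a dual move the limit is $f(x)-\min_K\T_x$, which vanishes only when the algorithm halts. In that case we regard the dual move as lasting forever, and all later iterates as equal to the optimal point found.

We next compare the law of the process with a Gibbs density. The comparison needs no mixing estimate, and the process need not be near equilibrium.

\begin{lemma}\label{lem:density}
For each $t\ge0$ and each mode $i$, the measure $\Pr(Z_t\in\cdot\,,\ I_t=i)$ has a density $p_i(t,\cdot)$ on $\cZ$, and
\[
 p_i(t,z)\le\frac{e^3}{\vol(\cZ_0)}\exp\big((d+1)t-E_t(z)\big).
\]
\end{lemma}

\begin{proof}
Let $c=e^3/\vol(\cZ_0)$ and $n=d+1$. The bound holds at $t=0$ because $E_0\le3$. Let $p_i^{(m)}$ be the density restricted to paths with at most $m$ switches, with $p_i^{(-1)}=0$. Fix $z\in\cZ$ and put
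\[
 z_s=\phi^i_{s-t}z,\qquad Q(s)=\exp\Big(-\int_s^t\lambda_i(v,z_v)\,dv\Big).
\]
By Lemma~\ref{lem:state}, the set of $s\in[0,t]$ with $z_s\in\cZ$ is an interval $[s_0,t]$. Decomposing according to the last switch, and changing variables along the flow, shows inductively that the densities exist and satisfy
\[
 p_i^{(m)}(t,z)=\mathbf 1_{\{s_0=0\}}\,e^{n_it}p_i(0,z_0)Q(0)
 +\int_{s_0}^te^{n_i(t-s)}\big(\lambda_{\bar i}\,p_{\bar i}^{(m-1)}\big)(s,z_s)\,Q(s)\,ds .
\]
Let $W(s)=e^{-E_s(z_s)}Q(s)$. By Lemma~\ref{lem:exchange}, $W$ is absolutely continuous on $[s_0,t]$, and
\[
 W'=\big(-(\lambda_i-\lambda_{\bar i})+\lambda_i\big)W=\lambda_{\bar i}W .
\]
Suppose the claimed bound holds for $p^{(m-1)}$. Since $n_i\le n$,
\[
 p_i^{(m)}(t,z)\le ce^{nt}\big(\mathbf 1_{\{s_0=0\}}W(0)+W(t)-W(s_0)\big)\le ce^{nt}W(t)=ce^{nt-E_t(z)} .
\]
The lemma follows by induction and monotone convergence as $m\to\infty$.
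\end{proof}

Thus the energy is unlikely ever to be much larger than $dt$. The following consequence is proved in Appendix~\ref{app:gap}.

\begin{corollary}\label{cor:gap}
For $\delta\in(0,1)$, let $\theta(t)=(d+2)t+2d\log(6\chi)+5+\log(1/\delta)$. With probability at least $1-\delta$,
\[
 G(Z_t)\le C\,\theta(t)\,e^{-t/2}\qquad\text{for all }t\ge0 .
\]
\end{corollary}

\subsection{Provable minimization over a convex body}

Corollary~\ref{cor:gap} gives exponential decay in the time variable $t$. To obtain a rate in $k$, we must show that the moves are not too short. Here smoothness gives a square root: starting from its minimum, the energy needs time of order $e^{-t/4}$ to rise by one unit.

\begin{lemma}\label{lem:time}
Let $t_k$ be the time at which iteration $k$ ends, and let $\eta_j=\min(1,\sqrt{\xi_j/2})$. Then
\[
 e^{t_k/4}\ge1+\frac15\sum_{j=1}^k\eta_j .
\]
\end{lemma}

\begin{proof}
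Suppose $\sigma(z)\le0$, and follow the primal flow from $z$ for time $s\le1$. With $\gamma=1-e^{-s}$, Assumption \Acurv{} gives
\[
 G(\phi^\sP_sz)\le G(z)+\gamma\big(\sigma(z)-\tfrac12G(z)\big)+\tfrac C2\gamma^2\le(1-\tfrac\gamma2)G(z)+\tfrac C2s^2 .
\]
We have $e^{s/2}(1-\gamma/2)=\cosh(s/2)\le1+s^2/4$ and $G(z)\le3C$. Therefore
\begin{equation}\label{eq:climb}
 E_{t+s}(\phi^\sP_sz)-E_t(z)\le e^{t/2}\big(\tfrac34+\tfrac12e^{1/2}\big)s^2\le2e^{t/2}s^2 .
\end{equation}

A dual move ends at a state with $\lambda_\sD>0$, because this rate is nondecreasing along the move and has positive integral. So the $j$th primal move starts with $\sigma<0$. Along that move $\sigma$ is continuous. From the last time at which $\sigma\le0$ to the end of the move, the energy rises by exactly $\xi_j$. By \eqref{eq:climb}, the duration $s_j$ of the move satisfies $\min(s_j,1)\ge e^{-t_j/4}\eta_j$. Hence
\[
 e^{t_j/4}-e^{t_{j-1}/4}\ge e^{t_j/4}(1-e^{-s_j/4})\ge\tfrac15e^{t_j/4}\min(s_j,1)\ge\tfrac15\eta_j .
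\]
Summing over $j$, with $t_0=0$, proves the lemma.
\end{proof}

So $e^{t_k/2}$ is at least of order $k^2$. Inserting this into Corollary~\ref{cor:gap} gives our main result, whose proof is completed in Appendix~\ref{app:upper}.

\begin{theorem}\label{thm:upper}
Assume \emph{\Acvx}, \emph{\Acurv} and \emph{\Aball}, and let $\delta\in(0,1)$. With probability at least $1-2\delta$, the iterates of \emph{\ALG} satisfy
\[
 f(x_k)-f^\star\le\frac{400\,C}{k^2}\Big(12\,d\log(6\chi k)+\log\frac1\delta\Big)
 \qquad\text{for all }k\ge8\log\frac9\delta .
\]
Moreover, $\E[f(x_k)-f^\star]=O\big(dC\log(6\chi k)/k^2\big)$ for all $k\ge1$, and almost surely
\[
 \limsup_{k\to\infty}\frac{k^2}{\log k}\big(f(x_k)-f^\star\big)\le4800\,dC .
\]
\end{theorem}

The algorithm does not need to know $\delta$, the horizon or $f^\star$, and it evaluates $f$ only on $K$. The proof bounds the computable gap $G(x_k,\ell_k)$, so each iterate comes with a certificate of its accuracy.

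\subsection{Provable minimization over an arbitrary compact convex set}\label{sec:general}

If $f$ is smooth on all of $\R^d$, then $K$ need not have an interior. We attach a ball to $K$ in one extra dimension and penalize the extra coordinate. The proof is in Appendix~\ref{app:general}.

\begin{corollary}\label{cor:general}
Let $f\colon\R^d\to\R$ be convex with $L$-Lipschitz gradient. Let $K$ be any nonempty compact convex set of diameter at most $D$, and let $\bar u$ be any output of its oracle. Running \emph{\ALG} on an auxiliary problem in $\R^{d+1}$ produces points $\bar y_k\in K$, each a convex combination of $\bar y_{k-1}$ and one output of $\lmo$. They satisfy the conclusions of Theorem~\ref{thm:upper} with $d+1$ in place of $d$, and with
\[
 C=4LD^2,\qquad \chi=O\Big(1+\frac{\|\nabla f(\bar u)\|}{LD}\Big).
\]
Each oracle call for the auxiliary problem costs one oracle call for $(f,K)$ and $O(d)$ operations.
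\end{corollary}

\begin{remark}
If $f(x)=g(Ax)$ with $g$ smooth and convex on $\R^n$, we can apply Corollary~\ref{cor:general} to $g$ and the set $AK$, whose oracle is $v\mapsto A\lmo(A^\top v)$. The dimension in the rate is then the number $n$ of measurements, whatever the dimension of $K$.
\end{remark}

\section{From exact event times to an oracle algorithm}\label{sec:calls}

Each move of \ALG{} ends at the first point of a Poisson process with rate $\lambda(s)=\lambda_i(t+s,\phi^i_sz)$. One evaluation of $\lambda$ costs a value and a gradient of $f$ in a primal move, and one call to $\lmo$ in a dual move. By Lemma~\ref{lem:exchange}, $\lambda$ is nondecreasing, so its value at the right end of an interval bounds it on the whole interval. This lets us sample the event time exactly by thinning \cite{LS79}.

We process the intervals $[0,1],[1,2],\dots$ in order. To process $[b,c]$, evaluate $\lambda(c)$.
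\begin{itemize}
\item If $(c-b)\lambda(c)>1$, process the left half of $[b,c]$ and then the right half.
\item Otherwise, generate a Poisson process of rate $\lambda(c)$ on $[b,c]$ from left to right, and accept a point $s$ with probability $\lambda(s)/\lambda(c)$.
\end{itemize}
The first accepted point is the event time. The intervals that are not split form a partition that depends only on $\lambda$, so the sampled time has exactly the required law. Only the current interval needs to be stored. Both statements below are proved in Appendix~\ref{app:calls}.

\begin{lemma}\label{lem:thin}
Let $T\ge t$. For a move that starts at time $t$, the procedure finds the end of the move, or shows that it lasts beyond time $T$, using at most $14T+38$ evaluations of $\lambda$ in expectation.
\end{lemma}

\begin{theorem}\label{thm:calls}
Assume \emph{\Acvx}, \emph{\Acurv} and \emph{\Aball}. Let $\varepsilon\in(0,C]$ and $\delta\in(0,1)$, and put
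\[
 \Theta=\log\frac{6dC\chi}{\varepsilon\delta},\qquad T=2\log\frac{32\,dC\Theta}\varepsilon .
\]
Run \emph{\ALG} until time $T$ and return the current point $\hat x\in K$. Then $f(\hat x)-f^\star\le\varepsilon$ with probability at least $1-\delta$. The expected number of calls to $f$, $\nabla f$ and $\lmo$ is
\[
 O\Big(\sqrt{\frac{dC}\varepsilon}\ \Theta^{3/2}\Big).
\]
The algorithm stores $O(d)$ numbers and performs $O(d)$ operations per call.
\end{theorem}

Up to logarithms, this improves on the $O(C/\varepsilon)$ calls of the Frank--Wolfe method whenever $\varepsilon<C/d$. The construction of Corollary~\ref{cor:general} extends the bound to arbitrary compact convex sets.

\section{A matching lower bound}\label{sec:lower}

We now show that both the exponent $2$ and the factor $d$ in Theorem~\ref{thm:upper} are necessary. The lower bound uses only the form of the update.

\begin{definition}
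A \emph{Frank--Wolfe sequence} starts at an interior point of $K$ or at an output of $\lmo$, and satisfies
\[
 x_k=(1-\gamma_k)x_{k-1}+\gamma_k\lmo(g_k)
\]
for arbitrary $\gamma_k\in[0,1]$ and $g_k\in\R^d$.
\end{definition}

This covers every step-size rule and every way of averaging or perturbing the gradient, including \ALG. The $\gamma_k$ and $g_k$ may be random, and may be computed with unlimited memory and full knowledge of $f$ and $K$. The definition excludes away steps and fully corrective steps. It also excludes returning a point other than the current iterate.

\begin{theorem}\label{thm:lower}
For every $d\ge3$ there are a convex body $K\subset\R^d$, an oracle for $K$, and a function $f(x)=\frac12\|x-b\|^2$ satisfying \emph{\Acurv} with $C=3$, such that every Frank--Wolfe sequence satisfies
\[
 \limsup_{k\to\infty}\ k^2\big(f(x_k)-f^\star\big)\ge\frac d{324}\ge\frac{dC}{1000}.
\]
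\end{theorem}

\begin{proof}[Proof sketch]
Take $K$ to be a rounded simplex, with the minimizer at the center of a flat face. The iterates always carry some weight off this face. Making that weight decay like $1/k^2$ forces $\sum_{k\le n}\gamma_k\ge2\log n-O(1)$. On the other hand, each step moves toward one of $d-1$ corners. Every coordinate therefore traces a sawtooth with teeth of height about $\gamma_k$, and these contribute about $d\gamma_k^2$ to the error on average.
\end{proof}

The complete proof is in Appendix~\ref{app:lower}. Tracking the weight off the optimal face is the idea behind the bound of Canon and Cullum \cite{CC68}. The sawtooth estimate is what handles arbitrary steps and produces the factor $d$.

\section{Conclusion}

With the support function as kinetic energy, Hamiltonian dynamics accelerates convex optimization without projections. The discretization that achieves this is taken from sampling. It does not track the flow accurately, but it keeps the law of the iterates below a Gibbs density. The resulting rate $d\log k/k^2$ is optimal among Frank--Wolfe sequences up to the logarithm.

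Several questions remain. We do not know whether the factor $\log k$ is necessary. Unlike the methods of \cite{WSF26}, ours is randomized, and it would be interesting to match its rate and cost deterministically. Conditional gradient sliding \cite{LZ16} uses only $O(1/\sqrt\varepsilon)$ gradients, and one may ask whether this can be combined with our number of linear minimizations. Finally, we have not optimized constants, analyzed finite precision or run experiments.

\appendix

\section{Additional Related Works}\label{app:related}

\paragraph{Frank--Wolfe with averaged gradients.}
Calling the oracle on an average of past gradients, and measuring progress by the gap $G$, are established ideas \cite{Lan13,AW17,Nesterov18,DO19,LCGL20}. With the step sizes used in those works, the guarantee on general sets is $O(1/k)$. Continuous-time analyses appear in \cite{WRJ21,DO19,CLS21}. What is new in \ALG{} is the rule for the step sizes and its analysis.

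\paragraph{Rates beyond $1/k$.}
Open-loop step sizes give rates up to $1/k^2$ under growth conditions together with assumptions on the set or on the location of the minimizer \cite{WKP23}. Pokutta \cite{Pokutta26} proves $o(1/k)$ convergence under a local sharpness condition. Halbey et al.\ \cite{Halbey26} prove an $\Omega(1/k^2)$ lower bound on strongly convex sets for exact line search and short steps. Theorem~\ref{thm:lower} uses a different set, allows arbitrary steps and queries, and gives the dependence on $d$. At high accuracy, cutting-plane methods \cite{GLS88,LogLMO26} make fewer oracle calls than \ALG. They are not Frank--Wolfe sequences, and our improvement concerns methods with linear memory and linear cost per call.

\paragraph{Sampling methods for optimization.}
The overshooting rule and the balance of rates between two modes are those of event-chain Monte Carlo \cite{BKW09,PW12,MKK14}. Lemma~\ref{lem:density} is a time-dependent, one-sided form of its invariance property. The principle that the error is about the dimension times the temperature is central to simulated annealing for convex optimization \cite{KV06}, where the chain is run to near equilibrium at each temperature. Annealing with piecewise deterministic processes is studied in \cite{Mon16}, and Hamiltonian optimization with non-quadratic kinetic energy in \cite{MPT18}.

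\section{Proofs for the upper bounds}

\subsection{Proof of Lemma~\ref{lem:state}}\label{app:state}

By \Acvx, and \Acurv{} with $\gamma=1$, we have $0\le f-\T_x\le C/2$ on $K$ for every $x\in K$. So every tangent plane lies in $\cL$, and every $\ell\in\cL$ satisfies
\begin{equation}\label{eq:sandwich}
 \T_x-C\le\ell\le\T_x+\tfrac C2\quad\text{on }K,\qquad\text{for all }x\in K .
\end{equation}

\emph{Invariance.} Let $\ell\in\cL$, $u=u(\ell)$ and $u_o=u(\T_o)$. By \eqref{eq:sandwich},
\[
 \T_o(u)\le\ell(u)+C\le\ell(u_o)+C\le\T_o(u_o)+\tfrac32C ,
\]
so $u\in K_0$. Since $K_0$ and $\cL$ are convex, both flows preserve $\cZ$.

\emph{Initial state.} We have $\T_o(x_0)-\T_o(u_o)\le a\Gamma\le C$, so $x_0\in K_0$. Also $0\le\T_o-\ell_0\le C/2$ on $K$, so $\ell_0\in\cL$. The lower inequality is almost surely strict, which gives $\ell_0<f$ on $K$.

\emph{Bounds on $G$ and $\sigma$.} For $(x,\ell)\in\cZ$,
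\[
 G\le\big(\T_o(x)+\tfrac C2\big)-\big(\T_o(u)-C\big)\le3C .
\]
Moreover $\sigma=(\T_x-\ell)(u)-G/2$, which lies in $[-2C,C]$ by \eqref{eq:sandwich}.

\emph{Volume.} The point $x_0$ is uniform on a ball of radius $ar$, and $K_0\subseteq B(o,R)$. The ratio of these volumes is at most $\chi^d$. For $\ell\in\cL$, applying \eqref{eq:sandwich} on $B(o,r)$ confines $\ell(o)$ to an interval of length $3C/2$ and $\nabla\ell$ to a ball of radius $3C/(4r)$. For $\ell_0$, the corresponding length and radius are $C/4$ and $C/(8R)$. Hence
\[
 \vol(\cZ)/\vol(\cZ_0)\le\chi^d\cdot6\,(6R/r)^d\le(6\chi)^{2d}. \tag*{$\square$}
\]

\subsection{Proof of Corollary~\ref{cor:gap}}\label{app:gap}

Call a switch at time $t$ \emph{bad} if $E_t(Z_t)>\theta(t)$. We have $\lambda_\sP+\lambda_\sD\le2e^{t/2}$. By Lemmas~\ref{lem:state} and~\ref{lem:density}, the expected number of bad switches is
\begin{align*}
 \int_0^\infty\!\!\int_\cZ\sum_i(\lambda_ip_i)(t,z)\,\mathbf 1_{\{E_t(z)>\theta(t)\}}\,dz\,dt
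 &\le e^3(6\chi)^{2d}\int_0^\infty2e^{t/2}e^{(d+1)t-\theta(t)}\,dt\\
 &=4e^{-2}\delta\le\delta .
\end{align*}
So with probability at least $1-\delta$ there is no bad switch. Also $E_0\le3\le\theta(0)$. Between consecutive switches, $E_t(Z_t)$ is convex in $t$ and $\theta$ is affine, so $E_t(Z_t)\le\theta(t)$ there as well. On a move that lasts forever, the convex function $E_t(Z_t)$ does not tend to infinity, so it is nonincreasing. Thus $E_t(Z_t)\le\theta(t)$ for all $t$. \hfill$\square$

\subsection{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

The $\eta_j$ are independent, lie in $[0,1]$, and have mean $\int_0^1e^{-2v^2}dv\ge1/2$. By Hoeffding's inequality, $\Pr(\sum_{j\le k}\eta_j\le k/4)\le e^{-k/8}$. The sum of these probabilities over $k\ge8\log(9/\delta)$ is at most $\delta$, because $(1-e^{-1/8})^{-1}\le9$.

So with probability at least $1-2\delta$, the conclusion of Corollary~\ref{cor:gap} holds and, by Lemma~\ref{lem:time},
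\[
 t_k\ge\tau_k:=4\log(1+k/20)
\]
for every completed iteration $k\ge8\log(9/\delta)$. If the algorithm halts before completing iteration $k$, then $x_k$ is optimal and there is nothing to prove.

Since $\theta(0)\ge2(d+2)$, the function $\theta(t)e^{-t/2}$ is nonincreasing. Therefore
\[
 f(x_k)-f^\star\le G(x_k,\ell_k)\le C\theta(\tau_k)e^{-\tau_k/2}\le\frac{400\,C\,\theta(\tau_k)}{k^2}.
\]
Using $4(d+2)\le12d$, $1+k/20\le k$ and $5\le3\log6$, we get $\theta(\tau_k)\le12d\log(6\chi k)+\log(1/\delta)$. This proves the first claim.

Letting $k\to\infty$ and then $\delta\to0$ gives the almost sure claim. For the expectation, the error is always at most $3C$, which settles $k<100$. For $k\ge100$ we have $k\ge8\log(9k^2)$, so we may take $\delta=k^{-2}$. The exceptional event then contributes at most $6C/k^2$. \hfill$\square$

\subsection{Proof of Corollary~\ref{cor:general}}\label{app:general}

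Let $M=\|\nabla f(\bar u)\|+LD$, so that $\|\nabla f\|\le M$ on $K$. In $\R^d\times\R$, put $o=(\bar u,2D)$ and
\[
 \widehat K=\operatorname{conv}\big((K\times\{0\})\cup B(o,D)\big),\qquad \hat f(y,w)=f(y)+Mw .
\]
An oracle for $\widehat K$ calls $\lmo$ once and compares the result with the best point of the ball. It returns either a point $(u,0)$ with $u$ an output of $\lmo$, or a point of the ball.

Assumption \Aball{} holds with $r=D$ and $R=3D$. The projection of $\widehat K$ to $\R^d$ is $B(\bar u,D)$, so \Acurv{} holds with $C=4LD^2$. Also $\Gamma\le6\sqrt2\,MD$, which gives the stated bound on $\chi$.

Define the \emph{shadow} of $(u,0)$ to be $u$, and the shadow of a point of the ball to be $\bar u$. Each iterate $(y_k,w_k)$ of \ALG{} is built from such points by convex combinations. Let $\bar y_k\in K$ be built from their shadows by the same combinations. A point $(y,w)$ of either kind and its shadow $\bar y$ satisfy $\|y-\bar y\|\le w$, and convex combinations preserve this inequality. By convexity of $f$,
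\[
 \hat f(y_k,w_k)\ge f(\bar y_k)+\langle\nabla f(\bar y_k),y_k-\bar y_k\rangle+Mw_k\ge f(\bar y_k).
\]
Since $\min_{\widehat K}\hat f\le f^\star$, the error of $\bar y_k$ is at most the error of $(y_k,w_k)$. Theorem~\ref{thm:upper} applies to the latter. \hfill$\square$

\subsection{Proofs of Lemma~\ref{lem:thin} and Theorem~\ref{thm:calls}}\label{app:calls}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
At most $T+1$ unit intervals are processed, and $\lambda\le2e^{(T+1)/2}$ on them. An interval of length $2^{-j}$ is split only if $2^j<2e^{(T+1)/2}$. So splits occur at no more than $T+3$ different lengths.

Fix a length $w$, and let $J_1,\dots,J_m$ be the processed intervals of length $w$ that are split, from left to right. We have $\lambda>1/w$ at the right end of $J_1$, and hence on $J_2,\dots,J_{m-1}$. The event does not occur before $J_m$. So $m-2$ is at most the integral of $\lambda$ up to the event, whose mean is at most $1$. Thus $\E m\le3$.

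The expected number of processed intervals is therefore at most $(T+1)+2\cdot3(T+3)=7T+19$. Each costs one evaluation at its right end. Given that it is reached, an interval that is not split contains at most one candidate point in expectation. The total is at most $14T+38$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:calls}]
We have $\Theta\ge\log6$, so $T\le2\log32+4\Theta\le8\Theta$. Hence
\[
 \theta(T)\le24d\Theta+2d\Theta+3\Theta+\Theta\le30d\Theta .
\]
By Corollary~\ref{cor:gap}, with probability at least $1-\delta$ we have $G(Z_T)\le30\,dC\Theta\,e^{-T/2}\le\varepsilon$.

By Lemma~\ref{lem:time}, the number of iterations begun by time $T$ is at most the first index $N$ with $\sum_{j\le N}\eta_j>5e^{T/4}$. Wald's identity gives $\E N\le2(5e^{T/4}+1)$. By Lemma~\ref{lem:thin}, each iteration costs $O(T+1)$ oracle calls in expectation, conditionally on the past. The total is $O((T+1)e^{T/4})$, which is the stated bound. The state consists of $O(1)$ vectors, and each evaluation of $\lambda$ takes $O(1)$ vector operations.
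\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

\paragraph{The instance.}
Let $m=d-1\ge2$ and $\rho=1/(4m)$. Put
\[
 K=\operatorname{conv}(e_1,\dots,e_m)+B(0,\rho),\qquad
 x^\star=\frac1m\sum_{i=1}^me_i-\rho e_d,\qquad
 f(x)=\tfrac12\|x-x^\star+e_d\|^2 .
\]
The diameter of $K$ is $\sqrt2+2\rho<\sqrt3$, so \Acurv{} holds with $C=3$. The height $h(x)=\langle e_d,x\rangle+\rho$ is nonnegative on $K$, and
\begin{equation}\label{eq:error}
 f(x)-f(x^\star)=\tfrac12\|x-x^\star\|^2+h(x).
\end{equation}
So $x^\star$ is the minimizer. For $g\ne0$, let $\lmo(g)=e_i-\rho g/\|g\|$, where $i$ is the smallest index in $\{1,\dots,m\}$ that minimizes $\langle g,e_i\rangle$. Let $\lmo(0)=e_1$.

The only oracle output of height zero is $u^\circ=e_1-\rho e_d$, and interior points have positive height. By induction, every term of a Frank--Wolfe sequence has positive height or equals $u^\circ$.

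Suppose that $f(x_k)-f^\star\le\alpha/k^2$ for all $k\ge k_0$. We show that $\alpha\ge m/216$, which proves the theorem because $m\ge2d/3$. Put $v_k=x_k-x^\star$, so that $\|v_k\|^2\le2\alpha/k^2$ by \eqref{eq:error}. Enlarge $k_0$ so that $\|v_k\|\le1/(12m)$ for $k\ge k_0$. Then $x_{k_0}\ne u^\circ$, so $h(x_{k_0})>0$. Below, $O(\cdot)$ hides quantities independent of $k$ and $n$.

\paragraph{One step.}
Let $k>k_0$. The oracle output used in step $k$ lies within distance $\rho$ of some $e_i$ with $i\le m$. Since $\frac1m+\rho+\frac1{12m}=\frac4{3m}\le\frac23$, the coordinates of $v_k$ satisfy
\begin{equation}\label{eq:saw}
 v_{k,i}-v_{k-1,i}\ge\frac{\gamma_k}3,\qquad
 v_{k,j}-v_{k-1,j}\ge-\frac{4\gamma_k}{3m}\quad(j\le m,\ j\ne i).
\end{equation}
In particular $\gamma_k\le3(\|v_k\|+\|v_{k-1}\|)$. This gives $\gamma_k\le1/4$ and $\gamma_k=O(1/k)$.

\paragraph{The steps must be large.}
Let $S_n=\sum_{k_0<k\le n}\gamma_k$. We have $h(x_k)\ge(1-\gamma_k)h(x_{k-1})$, and $1-\gamma\ge e^{-\gamma-\gamma^2}$ for $\gamma\le1/4$. By \eqref{eq:error}, $h(x_n)\le\alpha/n^2$. Since $\sum_k\gamma_k^2<\infty$, it follows that
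\begin{equation}\label{eq:large}
 S_n\ge2\log n-O(1).
\end{equation}

\paragraph{The steps must be small.}
Let $\Phi_k=\sum_{j\le m}v_{k,j}^3$. For real $p,q$,
\[
 q^3-p^3=(q-p)(p^2+pq+q^2),\qquad \tfrac14(q-p)^2\le p^2+pq+q^2\le\tfrac32(p^2+q^2).
\]
Apply the lower bound to coordinate $i$ and the upper bound to the other coordinates. With \eqref{eq:saw}, this gives
\[
 \Phi_k-\Phi_{k-1}\ge\frac{\gamma_k^3}{108}-\frac{2\gamma_k}m\big(\|v_k\|^2+\|v_{k-1}\|^2\big)
 \ge\frac{\gamma_k^3}{108}-\frac{8\alpha\gamma_k}{m(k-1)^2}.
\]
We multiply by $(k-1)^2$ and sum over $k_0<k\le n$. Since $|\Phi_k|\le\|v_k\|^3=O(k^{-3})$, summation by parts shows that the left side is $O(1)$. Therefore
\[
 \sum_{k_0<k\le n}(k-1)^2\gamma_k^3\le\frac{864\,\alpha}mS_n+O(1).
\]
By H\"older's inequality,
\[
 S_n^3\le\Big(\sum_{k_0<k\le n}(k-1)^2\gamma_k^3\Big)\Big(\sum_{k_0<k\le n}\frac1{k-1}\Big)^2
 \le\Big(\frac{864\,\alpha}mS_n+O(1)\Big)\big(\log n+O(1)\big)^2 .
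\]
Divide by $S_n(\log n)^2$ and let $n\to\infty$. By \eqref{eq:large}, we obtain $4\le864\,\alpha/m$, that is, $\alpha\ge m/216$. \hfill$\square$

\end{document}
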